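\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert_1}
\newcommand{\lead}[1]{\smallskip\noindent\emph{#1}}
\newcommand{\Par}[1]{\smallskip\noindent\textbf{#1}}

\title{An FPRAS for the Total Variation Distance\\ of Hidden Markov Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hidden Markov models over a finite horizon, mixtures of product distributions and latent tree models are all weighted automata. Equality of two such models can be tested in polynomial time, while computing their total variation distance is \#P-hard. For mixtures, relative approximation was known to take polynomial time when the number of components is fixed. We give a randomized relative approximation scheme whose running time is polynomial in the horizon, the number of hidden states and the inverse of the error. It applies to the $\ell_1$-norm of any weighted word or tree automaton with weights of both signs. It remains polynomial when two hidden Markov models emit the coordinates in different orders. For automata over a common order or tree, we also obtain such schemes for one minus the distance and for the number of inputs with non-zero value.
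\end{abstract}

\section{Introduction}

\lead{From equivalence to distance.}
A basic question about two probabilistic systems is whether they produce the same distribution of observations. When one system is an abstraction, a compression or a perturbation of the other, the answer is usually negative, and we want to know how far apart they are. The standard measure is the \emph{total variation distance}
\[
 d(P,Q)=\tfrac12\sum_w |P(w)-Q(w)|,
\]
which is the largest difference between the probabilities that the two systems give to one event.

\lead{Models with hidden states.}
A \emph{hidden Markov model} (HMM), or labeled Markov chain, moves among finitely many states and emits one letter per step. Only the letters are observed. A mixture of product distributions is the special case in which the state never changes, and a latent tree model replaces the line of time by a tree. In each case $P-Q$ is computed by a weighted automaton with weights of both signs. The distance is half of the $\ell_1$-norm of this function.

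\lead{Classical questions.}
Whether $d(P,Q)=0$ is decidable in polynomial time by linear algebra~\cite{Sch61,Tze92}. Computing the distance is NP-hard~\cite{LP02} and even \#P-hard~\cite{Kie18}, already for product distributions~\cite{BGM23}. For acyclic chains, sampling gives \emph{additive} error $\eps$ in time polynomial in $1/\eps$~\cite{Kie18}.

\lead{Motivation for relative error.}
An additive estimate says nothing about models that are very close, which is the typical situation when they differ in the handling of a rare fault.

\begin{exa}\label{ex:intro}
Let $P=(1-\theta)R+\theta P'$ and $Q=(1-\theta)R+\theta Q'$ be distributions on words of length $n$, where $\theta=2^{-n}$. Then $d(P,Q)=\theta\cdot d(P',Q')$, and polynomially many samples from $P$ and $Q$ are unlikely to show any difference. The common part $R$ may be implemented by unrelated hidden states in the two models. So it need not be possible to remove it by matching states or transitions.
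\end{exa}

\lead{The open problem.}
A \emph{fully polynomial randomized approximation scheme} (FPRAS) achieves relative error $\eps$ in time polynomial in the input size and $1/\eps$. Such schemes are known for the distance between models \emph{without} hidden states: product distributions~\cite{FGJW23}, Markov chains~\cite{FLL24}, and Bayesian networks over a common graph of bounded treewidth~\cite{BGM24}. Mixtures of product distributions were considered in~\cite{BGM25a}, which gives an equivalence test. Their distance was then approximated by Feng, Fu, Yang and Zhang~\cite{FFYZ26} and, deterministically, by Fu~\cite{Fu26}, who also treats mixtures of Markov chains and latent-tree Ising models. These algorithms are polynomial for a fixed number of components. To our knowledge it has remained open whether there is an FPRAS when the number of components, or more generally of hidden states, is part of the input.

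\lead{Our contributions.}
We answer this question positively.
\begin{itemize}
\item \emph{Distance.} The $\ell_1$-norm of a weighted word or tree automaton has an FPRAS (Theorem~\ref{th:common}). For two HMMs or mixtures with $k$ hidden states in total, over words in $\Sigma^n$, the algorithm uses
\[
 O\big(n^2k^3|\Sigma|\,\eps^{-2}\log(nk|\Sigma|/\eps)\big)
\]
arithmetic operations and succeeds with probability at least $3/4$.
\item \emph{Different orders.} There is an FPRAS even if the two HMMs emit the coordinates in different orders, or if one model is an HMM and the other is a latent tree model of arbitrary shape (Theorem~\ref{th:orders}).
\item \emph{Overlap and support.} Over a common order or tree, there is also an FPRAS for $1-d(P,Q)$, which is twice the error probability of the best test between $P$ and $Q$. There is one as well for the number of inputs on which an automaton over $\Q$ or $\F_p$ is non-zero (Theorem~\ref{th:common}).
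\item \emph{Further models.} The results extend to chains that emit finite words of unbounded length, in time polynomial in the expected length. They also extend to marginals of graphical models of bounded treewidth (Section~\ref{s:models}).
\end{itemize}
Table~\ref{tab} gives a summary. In Section~\ref{s:discussion} we show that a deterministic scheme would derandomize additive approximate counting for DNF formulas.

\lead{Technical contributions.}
Our method resembles the one by which Chatterjee, Henzinger and Otop~\cite{CHO19} evaluate nested weighted automata over Markov chains. They replace a sub-computation by its expected value \cite[Section~7.2]{CHO19}. They keep the number of simulated runs bounded by discarding a run that is dominated by another one \cite[Section~8.2]{CHO19}. They also cut off long computations by an exponential tail bound \cite[Section~8.3]{CHO19}. None of their theorems is needed here, but our proof has analogues of the first two steps, and Theorem~\ref{th:lmc} uses the third.
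\begin{itemize}
\item We keep a bounded number of weighted partial runs. In the analysis, the unread part of the input is replaced by its total contribution, which is an expected value up to scaling. The resulting quantity is a martingale. It starts at the correct answer and ends at the output.
\item Weights cancel, so a run need not be dominated by any single other run. However, every run is dominated by a \emph{fraction} of all the runs together, and the fractions sum to $O(k)$. Discarding runs at random according to these fractions keeps the variance small. For different orders, we apply the linear relations of one automaton to the other one and estimate their violation by a recursive call.
\item For words of unbounded length, we cut off where the tail is small compared with the least possible non-zero answer.
\end{itemize}

\lead{Related works.}
The closest work is~\cite{Fu26}, which is based on compressing zonotopes; the scheme of alternately extending and compressing a description also underlies~\cite{FLL24}. Our fractions are bounds on the \emph{sensitivities} of Langberg and Schulman~\cite{LS10}. For the $\ell_1$-norm they are approximate Lewis weights~\cite{Lew78}, whose use for row sampling and whose iterative computation are due to Cohen and Peng~\cite{CP15}. Unbiased resampling is standard for particle filters~\cite{DM04}. Samples are propagated layer by layer also in the FPRAS for counting the words accepted by a non-deterministic automaton~\cite{ACJR21}, where nothing cancels. Testing the linear relations of one automaton on another is the idea of the exact identity test of Gurjar, Korwar, Saxena and Thierauf~\cite{GKST17}; Section~\ref{s:orders} makes it quantitative. Relative approximation of $1-d$ was studied for product distributions in~\cite{BGM25b}. Distances over infinite words~\cite{CK14} are outside the scope of this paper. We prove every sampling and linear-algebra lemma that we use.

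\section{Preliminaries}

\Par{Inputs.}
Let $\Sigma$ be a finite alphabet and $X$ a finite set of \emph{positions}. An \emph{input} is an element $w\in\Sigma^X$. For $f\colon\Sigma^X\to\Q$ we put $\norm{f}=\sum_w|f(w)|$. Vectors are rows, and numbers are written in binary. The field $\F$ is $\Q$ unless stated otherwise.

\Par{Word automata.}
A \emph{word automaton} consists of an ordering $i_1,\dots,i_n$ of $X$, an initial vector $\alpha$, matrices $M_t(a)$ for $1\le t\le n$ and $a\in\Sigma$, and a final vector $\eta$. It computes
\[
 f(w)=\ip{\alpha M_1(w[i_1])\cdots M_n(w[i_n])}{\eta}.
\]
Its \emph{width} is the largest dimension that occurs. All $n$ layers are listed, so the length $n$ is in effect given in unary.

\Par{Tree automata.}
A \emph{tree automaton} is based on a rooted tree that has at least one inner node and in which every inner node has two children. Every position labels exactly one leaf, and the remaining leaves are \emph{blank}. An input $w$ assigns a vector $x_v(w)$ to each node $v$:
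\begin{enumerate}
\item at the leaf of position $i$, it is the unit vector $e_{w[i]}\in\F^\Sigma$;
\item at a blank leaf, it is the scalar $1$;
\item at an inner node $v$ with children $v'$ and $v''$, it is $\beta_v(x_{v'}(w),x_{v''}(w))\in\F^{k_v}$, where $\beta_v$ is a bilinear map given by its table of coefficients.
\end{enumerate}
The automaton computes $f(w)=\ip{x_{\mathrm{root}}(w)}{\eta}$ for a final vector $\eta$. Its \emph{width} is the largest $k_v$. It is \emph{non-negative} if all coefficients and all entries of $\eta$ are non-negative. A word automaton is a tree automaton on a \emph{comb}, which starts from a blank leaf and joins the positions one at a time. We use the same letter for an automaton and its function.

Every entry of $x_v(w)$ is a sum of at most exponentially many products, each of which uses a table at most once. Hence these vectors have polynomial bit length. In particular, we can compute a polynomially bounded integer $\Lambda$ such that all their non-zero entries have absolute value in $[2^{-\Lambda},2^{\Lambda}]$.

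\begin{fact}\label{f:closure}
The following hold for tree automata, and for word automata with ``order'' in place of ``tree''.
\begin{enumerate}
\item A linear combination of automata over one tree is computed by an automaton over that tree, whose width is the sum of their widths.
\item Fixing the letters at a set $Y$ of positions yields an automaton on $X\setminus Y$ of no larger width. Its tree depends only on $Y$ and the original tree.
\end{enumerate}
\end{fact}

For (1), run the automata side by side and concatenate their vectors at the inner nodes. We call this the \emph{direct sum}. For (2), substitute the fixed letters into the tables or matrices.

\section{Problems}

We consider three sums over all inputs.
\begin{itemize}
\item[(Q1)] The \emph{norm question} asks for $\norm{f}$, given an automaton $f$.
\item[(Q2)] The \emph{overlap question} asks for $\sum_w\min(f'(w),f''(w))$, given non-negative automata $f',f''$ over the same tree.
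\item[(Q3)] The \emph{support question} asks for $|\{w: f(w)\ne0\}|$, given an automaton $f$ over $\Q$ or over a prime field $\F_p$.
\end{itemize}
For distributions $P$ and $Q$, the norm of $P-Q$ is $2d(P,Q)$, and the overlap of $P$ and $Q$ is $1-d(P,Q)$. A relative approximation of one of these numbers does not give a relative approximation of the other.

\Par{Approximation schemes.}
Let $Z$ be the answer to a question. An FPRAS receives the instance and rationals $\eps,\delta\in(0,1)$. It runs in time polynomial in the size of the instance, $1/\eps$ and $\log(1/\delta)$. With probability at least $1-\delta$ it returns $\tilde Z\ge0$ with $|\tilde Z-Z|\le\eps Z$. It suffices to achieve $\delta=1/3$, since we can take the median of $O(\log(1/\delta))$ independent runs.

\section{Basic results on populations}\label{s:basic}

In this section we reduce (Q1)--(Q3) to a deterministic problem about explicit lists of vectors.

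\subsection{Resampling}

The first lemma shortens a sum whose terms are unknown. It needs only an upper bound on the fraction that each term contributes.

\begin{lem}\label{l:resample}
Given rationals $s_1,\dots,s_m\ge0$ and an integer $\Gamma\ge\sum_is_i$, we can compute positive probabilities $p_1,\dots,p_m$ with the following properties. Their common denominator is a power of two below $2m(\Gamma+1)$. Moreover, let $z_1,\dots,z_m\ge0$ have sum $Z$ and satisfy $z_i\le s_iZ$ for all $i$. If $i_1,\dots,i_N$ are drawn independently from $p$, then $Z'=\sum_{j=1}^N z_{i_j}/(Np_{i_j})$ satisfies
\[
 \E Z'=Z,\qquad \E Z'^2\le\Big(1+\frac{2(\Gamma+1)}{N}\Big)Z^2 .
\]
\end{lem}

\begin{proof}
Let $T$ be the power of two with $m(\Gamma+1)\le T<2m(\Gamma+1)$. The integers $t_i=\lfloor ms_i\rfloor+1$ sum to at most $T$. Increase $t_1$ until the sum is $T$, and put $p_i=t_i/T$. Then $s_i/p_i\le2(\Gamma+1)$. For one draw, the variable $z_i/p_i$ has mean $Z$ and second moment
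\[
 \sum_i\frac{z_i^2}{p_i}\le\sum_iz_i\frac{s_iZ}{p_i}\le2(\Gamma+1)Z^2 .
\]
The variable $Z'$ is the average of $N$ independent copies of it.
\end{proof}

\begin{lem}\label{l:accumulate}
Let $Z_0=Z$ be a constant, and let $Z_0,\dots,Z_n$ be a non-negative martingale such that $\E[Z_t^2\mid\text{past}]\le(1+\frac{\eps^2}{8n})Z_{t-1}^2$ for all $t\ge1$. Then $|Z_n-Z|\le\eps Z$ with probability at least $3/4$.
\end{lem}

\begin{proof}
We have $\E Z_n=Z$ and $\E Z_n^2\le e^{\eps^2/8}Z^2\le(1+\eps^2/4)Z^2$. If $Z=0$, then $Z_n=0$ almost surely. Otherwise apply Chebyshev's inequality.
\end{proof}

\subsection{The main algorithm}

\Par{Tests.}
A \emph{test} at an inner node is one of the following functions of the vector at that node, depending on the question:
\begin{align*}
 \text{(Q1)}\quad& h(x)=|\ip{x}{c}|, &&c\text{ arbitrary};\\
 \text{(Q2)}\quad& h(x',x'')=\min(\ip{x'}{c'},\ip{x''}{c''}), &&c',c''\text{ non-negative};\\
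 \text{(Q3)}\quad& h(x)=1\text{ if }\ip{x}{c}\ne0,\text{ and }0\text{ otherwise}, &&c\text{ arbitrary}.
\end{align*}
For (Q2) we work with the direct sum of $f'$ and $f''$, whose vectors are pairs $(x',x'')$. Let $\varphi$ be the test at the root given by the final vector, or by the two final vectors. In all three cases the answer is $Z=\sum_w\varphi(x_{\mathrm{root}}(w))$.

\Par{Populations and shares.}
A \emph{particle} at a node $v$ is a pair $(\omega,x)$, where $\omega$ is a positive rational \emph{weight} and $x=x_v(w)$ for some input $w$. A \emph{population} is a list of particles $(\omega_i,x_i)_{i=1}^m$. Rationals $s_1,\dots,s_m\ge0$ are \emph{shares} of this population if
\begin{equation}\label{eq:share}
 \omega_i\,h(x_i)\le s_i\sum_{l=1}^m\omega_l\,h(x_l)\qquad\text{for all $i$ and all tests $h$.}
\end{equation}

\begin{exa}
Consider (Q1) and a population with unit weights, consisting of $m-1$ copies of $(1,1)$ and one vector $(1,1+\theta)$ with $\theta\neq0$. Each copy can be given the share $1/(m-1)$. The last vector needs the share $1$, however small $\theta$ is, because only it survives the test with $c=(1,-1)$. This is how a rare difference, as in Example~\ref{ex:intro}, is protected from being discarded.
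\end{exa}

\lead{Key ideas.}
We evaluate the automaton bottom-up on all inputs at once, and keep only $N$ particles at each node. The contribution of a particle to the answer depends on the rest of the input, and we cannot compute it. But it is a non-negative combination of tests. So shares bound it, and Lemma~\ref{l:resample} applies.

\begin{lem}\label{l:main}
Consider one of the questions (Q1)--(Q3). Suppose that for every population of $m$ particles at an inner node we can compute in polynomial time shares with sum at most $\Gamma(m)$. Here $\Gamma(m)$ is a non-decreasing, polynomial-time computable integer, bounded by $1+\log_2m$ times a polynomial in the size of the instance. Then the question has an FPRAS.
\end{lem}

\begin{proof}
Let $n$ be the number of inner nodes. Let $N$ be the least positive integer with
\[
 N\ge16n(\Gamma+1)/\eps^2,\qquad\text{where }\Gamma=\Gamma\big(\max(N,|\Sigma|)^2\big).
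\]
By the assumption, $N$ is polynomially bounded.

\Par{The algorithm.}
The leaf of a position receives the population $((1,e_a))_{a\in\Sigma}$, and a blank leaf receives the single particle $(1,1)$. We process the inner nodes one at a time, children before parents. At a node $v$ we do the following.
\begin{enumerate}
\item For every particle $(\omega,x)$ of the first child and $(\tilde\omega,\tilde x)$ of the second child, form the \emph{candidate} $(\omega\tilde\omega,\beta_v(x,\tilde x))$. Call the candidates $(\omega_i,x_i)_{i=1}^m$. Note that $m\le\max(N,|\Sigma|)^2$.
\item Compute shares of the candidates, and from them the probabilities $p_i$ of Lemma~\ref{l:resample}.
\item Draw $i_1,\dots,i_N$ independently from $p$. The population of $v$ is $(\omega_{i_j}/(Np_{i_j}),\,x_{i_j})_{j=1}^N$.
\end{enumerate}
We output the sum of $\omega\varphi(x)$ over the population of the root.

The two children of $v$ cover disjoint sets of positions, so every candidate vector has the form $x_v(w)$. Every weight is a product of at most $n$ quotients of polynomially bounded integers. Thus all numbers have polynomial length. The draws need only fair coins, and the algorithm runs in polynomial time.

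\Par{The martingale.}
The \emph{frontier} after $t$ steps consists of the nodes that have a population and do not have a parent with a population. Every path from a leaf to the root meets the frontier exactly once. A \emph{selection} picks one particle at each frontier node. Its weight is the product of the weights of these particles. Its value is obtained by evaluating the unprocessed nodes on their vectors and applying $\varphi$ at the root. Let $Z_t$ be the sum, over all selections, of weight times value. Then $Z_0=Z$, and $Z_n$ is the output.

Fix the outcome of the first $t-1$ steps, and let $v$ be the node processed in step $t$. A selection before this step consists of a candidate $i$ at $v$ and a choice $\sigma$ of particles at the frontier nodes other than the children of $v$. For fixed $\sigma$, the vector at the root depends linearly on the vector at $v$. In the case (Q2), this linear map acts on the two components separately and has non-negative coefficients. Hence the value of the selection is $h_\sigma(x_i)$ for a test $h_\sigma$ that does not depend on $i$. Let $\omega_\sigma$ be the product of the weights in $\sigma$, and put
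\[
 z_i=\omega_i\sum_\sigma\omega_\sigma h_\sigma(x_i).
\]
Then $Z_{t-1}=\sum_iz_i$. Multiplying \eqref{eq:share} for $h_\sigma$ by $\omega_\sigma$ and summing over $\sigma$ gives $z_i\le s_iZ_{t-1}$. The step does not change the other frontier nodes, so $Z_t=\sum_jz_{i_j}/(Np_{i_j})$.

By Lemma~\ref{l:resample} and the choice of $N$, the sequence $(Z_t)$ satisfies the assumptions of Lemma~\ref{l:accumulate}. So the output has relative error at most $\eps$ with probability at least $3/4$.
\end{proof}

\section{Results on automata over a common tree}\label{s:common}

It remains to compute shares with a small sum. Throughout this section, $k$ bounds the width of the given automata.

\subsection{The norm question}

\lead{Key ideas.}
Suppose that $a_i$ is a linear combination of $a_1,\dots,a_m$ in which all coefficients have absolute value at most $s_i$. Then $s_i$ is a share, by the triangle inequality. We find such combinations by weighted least squares. The weights approximate the Lewis weights~\cite{Lew78}, and we compute them by a doubling variant of the iteration of~\cite{CP15} that stays within the rationals.

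\begin{lem}\label{l:lewis}
Given $a_1,\dots,a_m\in\Q^k$, we can compute in polynomial time rationals $s_i$ and $C_{il}$ such that
\[
 a_i=\sum_{l=1}^mC_{il}\,a_l,\qquad |C_{il}|\le s_i,\qquad\sum_{i=1}^ms_i\le64(k+1).
\]
The numbers $s_i$ alone take $O(mk^2\log(2m))$ arithmetic operations.
\end{lem}

\begin{proof}
If all vectors are zero, take $s=0$ and $C=0$. Otherwise keep only a maximal linearly independent set of columns of the matrix with rows $a_i$. This preserves all linear relations among the rows. So we may assume that the $a_i$ span $\Q^r$, where $r\le\min(k,m)$.

For a vector $u\in\Q^m$ with positive entries, define
\[
 G(u)=\sum_l\frac{a_l^{\top}a_l}{u_l},\qquad\tau_i(u)=a_i\,G(u)^{-1}a_i^{\top}.
\]
The matrix $G(u)$ is positive definite. We use three properties.
\begin{itemize}
\item[(P1)] $\sum_i\tau_i(u)/u_i=r$, as this sum is the trace of $G(u)^{-1}G(u)$.
\item[(P2)] $\tau_i(u)\le u_i$, since $G(u)\succeq a_i^{\top}a_i/u_i$.
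\item[(P3)] $\tau_i(\rho u)=\rho\,\tau_i(u)$ for $\rho>0$. If $u\le u'$ entrywise, then $G(u)\succeq G(u')$ and hence $\tau_i(u)\le\tau_i(u')$.
\end{itemize}

\Par{The iteration.}
Start with $u_i=1/m$ for all $i$. In each round, simultaneously double every $u_i$ for which $\tau_i(u)>4u_i^2$. By (P3) no $\tau_i$ ever decreases, so the following invariant holds:
\begin{equation}\label{eq:inv}
 \text{for every $i$,}\quad u_i=1/m\quad\text{or}\quad u_i^2\le\tau_i(u).
\end{equation}
Together with (P2), it gives $u_i\le1$. Together with (P1), it gives $\sum_iu_i\le1+r$. So the iteration eventually stops changing, at a vector $u^*$ with $\tau_i(u^*)\le4(u_i^*)^2$ for all $i$.

\Par{The number of rounds.}
For the current vector $u$, let $\rho=\max_iu_i^*/u_i$. All these ratios are powers of two, and initially $\rho\le m$. Suppose that $\rho\ge8$, and let $i$ attain the maximum. Then $u_i^*>1/m$. By (P3) and by \eqref{eq:inv} for $u^*$,
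\[
 \tau_i(u)\ge\tau_i(u^*)/\rho\ge(u_i^*)^2/\rho=\rho u_i^2>4u_i^2 .
\]
So every such $u_i$ is doubled, and $\rho$ is halved. We stop after $\lceil\log_2m\rceil$ rounds. At that point $u\le u^*\le4u$, and therefore
\[
 \tau_i(u)\le\tau_i(u^*)\le4(u_i^*)^2\le64u_i^2 .
\]

\Par{The coefficients.}
Put $s_i=64u_i$ and $C_{il}=a_iG(u)^{-1}a_l^{\top}/u_l$. Then $\sum_lC_{il}a_l=a_iG(u)^{-1}G(u)=a_i$. The Cauchy--Schwarz inequality gives
\[
 |C_{il}|\le\sqrt{\tau_i(u)\tau_l(u)}\,/u_l\le64u_i=s_i .
\]
Also $\sum_is_i\le64(k+1)$. The choice of columns and each round take $O(mk^2)$ operations. Every $u_i$ is a power of two divided by $m$ and lies in $[1/m,1]$, so all numbers have polynomial length.
\end{proof}

\begin{lem}\label{l:norm}
For (Q1), shares with sum at most $64(k+1)$ can be computed in polynomial time.
\end{lem}

\begin{proof}
Apply Lemma~\ref{l:lewis} to $a_i=\omega_ix_i$. For every $c$ we have
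$|\ip{a_i}{c}|\le\sum_l|C_{il}|\,|\ip{a_l}{c}|\le s_i\sum_l|\ip{a_l}{c}|$, which is \eqref{eq:share}.
\end{proof}

\subsection{The overlap question}

\lead{Key ideas.}
A test is bounded by a sum of simpler tests, each of which looks at one state of each automaton. For one pair of states we group the particles by the ratio of the two entries, much as likelihood ratios are grouped in~\cite{FLL24}. Within a group, all the simpler tests are proportional up to a factor of $2$.

\begin{lem}\label{l:overlap}
For (Q2), shares with sum at most $2k^2(4\Lambda+1)$ can be computed in polynomial time.
\end{lem}

\begin{proof}
Write $x_i=(x_i',x_i'')$. For a coordinate $a$ of the first component, a coordinate $b$ of the second component and an integer $r$, define the group
\[
 B_{a,b,r}=\big\{i:\ x_i'[a]>0,\ x_i''[b]>0,\ 2^r\le x_i'[a]/x_i''[b]<2^{r+1}\big\}
\]
and its mass $W_{a,b,r}=\sum_{l\in B_{a,b,r}}\omega_lx_l''[b]$. A group is empty unless $|r|\le2\Lambda$. Put
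\[
 s_i=\sum_{(a,b,r):\ i\in B_{a,b,r}}\frac{2\,\omega_ix_i''[b]}{W_{a,b,r}} .
\]
Each non-empty group contributes $2$ to $\sum_is_i$, which gives the stated bound.

Let $h$ be the test given by $c',c''$, and let $h_{a,b}(x)=\min(x'[a]c'[a],\,x''[b]c''[b])$. On non-negative numbers, $\min$ is monotone and subadditive in each argument. Hence $h_{a,b}\le h\le\sum_{a,b}h_{a,b}$ on non-negative vectors.

Fix $a,b$ and $i$. If $i$ lies in no group $B_{a,b,r}$, then $h_{a,b}(x_i)=0$. Otherwise let $i\in B_{a,b,r}$ and put $\theta=\min(2^rc'[a],c''[b])$. Every $l$ in this group satisfies $\theta x_l''[b]\le h_{a,b}(x_l)\le2\theta x_l''[b]$. Therefore
\[
 \omega_ih_{a,b}(x_i)\le\frac{2\,\omega_ix_i''[b]}{W_{a,b,r}}\cdot\theta W_{a,b,r}
 \le\frac{2\,\omega_ix_i''[b]}{W_{a,b,r}}\sum_{l=1}^m\omega_lh(x_l).
\]
Summing over $a$ and $b$ gives \eqref{eq:share}.
\end{proof}

\subsection{The support question}

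Here we peel off disjoint bases, an idea known from the sparsification of linear codes~\cite{KPS25}.

\begin{lem}\label{l:support}
For (Q3), shares with sum at most $k(1+\log_2m)$ can be computed in polynomial time.
\end{lem}

\begin{proof}
Zero vectors receive the share $0$. Take the other particles in order of non-increasing weight. Insert each of them into the first of the initially empty lists $B_1,B_2,\dots$ whose vectors do not span its vector. If particle $i$ enters $B_r$, put $s_i=1/r$. Each list has at most $k$ members, so $\sum_is_i\le k\sum_{r\le m}1/r\le k(1+\log_2m)$.

Suppose that $i\in B_r$ and $\ip{x_i}{c}\ne0$. For each $r'<r$, the vector $x_i$ is spanned by members of $B_{r'}$ that were inserted earlier. One of them, say $l$, has $\ip{x_l}{c}\ne0$, and its weight is at least $\omega_i$. Counting $i$ as well, we get $\sum_l\omega_lh(x_l)\ge r\omega_i$, which is \eqref{eq:share}.
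\end{proof}

We now collect the results of this section.

\begin{thm}\label{th:common}
The norm, overlap and support questions for tree automata have an FPRAS. For a word automaton of length $n$ and width $k$, the norm can be approximated within relative error $\eps$, with probability at least $3/4$, using $O(n^2k^3|\Sigma|\eps^{-2}\log(nk|\Sigma|/\eps))$ arithmetic operations on numbers of polynomial length.
\end{thm}

\begin{proof}
Combine Lemma~\ref{l:main} with Lemmas~\ref{l:norm}, \ref{l:overlap} and~\ref{l:support}. For the norm of a word automaton we have $\Gamma=64(k+1)$ and $N=O(nk/\eps^2)$. Each of the $n$ steps has $m\le N|\Sigma|$ candidates. It costs $O(N|\Sigma|k^2\log(N|\Sigma|))$ operations by Lemma~\ref{l:lewis}.
\end{proof}

\begin{rem}[Contrast with non-deterministic automata]
The number of accepting runs of a non-deterministic finite automaton on words of length $n$ is computed by a word automaton over $\Q$. So (Q3) includes the counting problem of~\cite{ACJR21}. Theorem~\ref{th:common} also covers cases where runs cancel. Examples are the number of words with an odd number of accepting runs, and the number of words on which two weighted automata disagree.
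\end{rem}

\section{Results on automata with different orders}\label{s:orders}

If $P$ and $Q$ read the positions in different orders, Fact~\ref{f:closure} does not give a small automaton for $P-Q$. The restrictions of $Q$ to prefixes in the order of $P$ may span a space of exponential dimension. Thus Lemma~\ref{l:lewis} cannot be applied to the difference.

\lead{Key ideas.}
We follow the order of $P$ and apply Lemma~\ref{l:lewis} to $P$ alone. This gives linear relations among the restrictions of $P$, which the restrictions of $Q$ may violate. Each violation is a linear combination of restrictions of $Q$ only, so Theorem~\ref{th:common} estimates its norm. The violations cannot be much larger than the quantity we are estimating. Hence we can add them to the shares.

\begin{thm}\label{th:orders}
Fix $c\ge0$. There is an FPRAS for $\norm{f_1+\dots+f_c+g}$, given word automata $f_1,\dots,f_c$, each with its own order, and a tree automaton $g$, all on the same positions.
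\end{thm}

\begin{proof}
We use induction on $c$. The case $c=0$ is Theorem~\ref{th:common}. For $c\ge1$, write the sum as $F=f+g'$, where $f=f_c$. Rename the positions so that $f$ reads them in the order $1,\dots,n$. Let $k$ be the width of $f$, and put
\[
 \Gamma=64(k+1),\qquad\Gamma'=5\Gamma+4,\qquad N=\lceil16n(\Gamma'+1)/\eps^2\rceil .
\]
For $y\in\Sigma^t$, let $F_y$, $f_y$ and $g'_y$ be the functions obtained by fixing the first $t$ positions to $y$. For fixed $t$, the function $f_y$ depends linearly on the vector $x(y)=\alpha M_1(y[1])\cdots M_t(y[t])$.

\Par{The algorithm.}
After $t$ steps we hold a list of pairs $(\omega,y)$ with $\omega>0$ and $y\in\Sigma^t$. Initially it consists of the empty word with weight $1$. Let $Z_t$ be the sum of $\omega\norm{F_y}$ over the list. Then $Z_0=\norm{F}$. The value $Z_n$ is a sum of terms $\omega|F(y)|$, which we compute exactly and output.

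In step $t$ we extend every word in the list by every letter, keeping its weight. This gives candidates $(\omega_i,y_i)_{i=1}^m$ with $m\le N|\Sigma|$. The numbers $z_i=\omega_i\norm{F_{y_i}}$ sum to $Z_{t-1}$. Apply Lemma~\ref{l:lewis} to the vectors $\omega_ix(y_i)$ to obtain $s_i$ and $C_{il}$, and define
\begin{equation}\label{eq:residual}
 R_i=\omega_iF_{y_i}-\sum_lC_{il}\,\omega_lF_{y_l}
    =\omega_ig'_{y_i}-\sum_lC_{il}\,\omega_lg'_{y_l}.
\end{equation}
The second equality holds because the terms coming from $f$ cancel.

All restrictions in \eqref{eq:residual} fix the same positions. By Fact~\ref{f:closure}, the function $R_i$ is a sum of $c-1$ word automata and one tree automaton, all of polynomial size. We use the induction hypothesis to compute an estimate $\tilde r_i$ of $r_i=\norm{R_i}$, with relative error $1/2$ and failure probability $1/(12nN|\Sigma|)$. Let $\tilde r=\sum_i\tilde r_i$, and put
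\[
 s_i'=s_i+4(\Gamma+1)\,\tilde r_i/\tilde r ,
\]
where the second term is omitted if $\tilde r=0$. In every case $\sum_is_i'\le\Gamma'$. We apply Lemma~\ref{l:resample} to $s'$ and $\Gamma'$, and draw $N$ indices. The new list is $(\omega_{i_j}/(Np_{i_j}),\,y_{i_j})_{j=1}^N$. As in Lemma~\ref{l:main}, all numbers have polynomial length. For fixed $c$ the running time is polynomial.

\Par{Correct estimates give shares.}
The first expression in \eqref{eq:residual} and the triangle inequality give
\[
 z_i\le r_i+s_iZ_{t-1}\qquad\text{and}\qquad r_i\le z_i+s_iZ_{t-1}.
\]
Summing the second inequality, we get $\sum_ir_i\le(\Gamma+1)Z_{t-1}$. Suppose that all estimates are correct, so that $r_i/2\le\tilde r_i\le2r_i$. Then $\tilde r\le2(\Gamma+1)Z_{t-1}$. If $\tilde r=0$, all $r_i$ vanish. Otherwise
\[
 r_i\le2\tilde r_i\le4(\Gamma+1)\,\frac{\tilde r_i}{\tilde r}\,Z_{t-1}.
\]
In both cases the first inequality yields $z_i\le s_i'Z_{t-1}$.

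\Par{The error probability.}
Consider an idealized run that uses the same coins, but replaces every incorrect estimate $\tilde r_i$ by $r_i$. In each step the estimates are fixed before the indices are drawn. So Lemmas~\ref{l:resample} and~\ref{l:accumulate} apply to the idealized run, and it fails with probability at most $1/4$. There are at most $nN|\Sigma|$ estimates, so the real run differs from the idealized one with probability at most $1/12$. The total failure probability is at most $1/3$.
\end{proof}

\begin{cor}\label{c:trees}
Let $f,g$ be tree automata on the same positions, over arbitrary trees. Suppose that $f$ has $\ell$ leaves and that all its vectors have dimension at most $K$. Then $\norm{f-g}$ has a randomized relative approximation scheme whose running time is polynomial in the input size, $1/\eps$, $\log(1/\delta)$ and $K^{\log\ell}$.
\end{cor}

\begin{proof}
Traverse the tree of $f$ depth-first, always starting with the child that has more leaves. Each descent into a second child at least halves the number of leaves. So at most $\log_2\ell+1$ completed subtrees wait to be combined at any time. Store the tensor product of their vectors. Reading a letter and applying a map $\beta_v$ are linear operations on this product. This turns $f$ into a word automaton of width at most $K^{\log_2\ell+1}$, and Theorem~\ref{th:orders} applies with $c=1$.
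\end{proof}

\section{Results on probabilistic models}\label{s:models}

\subsection{Hidden Markov models and mixtures}

An HMM with horizon $n$ is a non-negative word automaton in which $\alpha$ is a distribution, every matrix $\sum_aM_t(a)$ is stochastic, and $\eta$ is the all-ones vector. A mixture $\sum_j\alpha[j]\prod_tp_{j,t}(w[t])$ of product distributions is the HMM with diagonal matrices $M_t(a)[j,j]=p_{j,t}(a)$. A mixture of Markov chains is an HMM whose state records the component and the last letter. Fact~\ref{f:closure} and Theorems~\ref{th:common} and~\ref{th:orders} now give the result announced in the title.

\begin{thm}\label{th:hmm}
There is an FPRAS for $d(P,Q)$ and one for $1-d(P,Q)$, given two HMMs $P,Q$ with the same horizon, written in unary. This includes mixtures of arbitrarily many product distributions or Markov chains. For $d(P,Q)$, the two models may emit the positions in different orders.
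\end{thm}

\subsection{Words of unbounded length}

We now consider the finite-word labeled Markov chains of~\cite{Kie18}. Such a chain has $k$ states, non-negative matrices $M(a)$, and a vector $\eta$ of stopping probabilities. In each state, the stopping probability and the transition probabilities sum to $1$. From every state the chain stops almost surely. Two initial distributions $\pi_1,\pi_2$ define distributions $P(w)=\ip{\pi_1M(w)}{\eta}$ and $Q(w)=\ip{\pi_2M(w)}{\eta}$ on $\Sigma^*$. Let $H$ be the least positive integer that bounds the expected length of the word emitted from every state. It can be found by solving a linear system.

\begin{thm}\label{th:lmc}
Both $d(P,Q)$ and $1-d(P,Q)$ can be approximated within relative error $\eps$, with probability at least $1-\delta$, in time polynomial in the input size, $H$, $1/\eps$ and $\log(1/\delta)$. In particular, there is an FPRAS for acyclic chains.
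\end{thm}

\begin{proof}
Let $Z$ be $\sum_w|P(w)-Q(w)|$ or $\sum_w\min(P(w),Q(w))$. Let $D$ be a common denominator of all probabilities in the input. Then $P(w)$ and $Q(w)$ are integer multiples of $D^{-(|w|+2)}$.

\Par{A non-zero answer is not too small.}
The spaces spanned by $\{M(w)\eta^{\top}:|w|\le t\}$ grow strictly with $t$ until they stabilize, and this happens by $t=k-1$. So if $P\ne Q$, they differ on a word of length less than $k$. If some word has positive probability under both $P$ and $Q$, then so does a word of length less than $k^2$: take a shortest suitable path in the graph of pairs of states. In both cases, $Z>0$ implies $Z\ge D^{-(k^2+1)}$.

\Par{Truncation.}
From every state, the chain emits at least $2H$ letters with probability at most $1/2$, by Markov's inequality. Hence it emits at least $2Hj$ letters with probability at most $2^{-j}$. Take the least $j$ with $2^{1-j}\le\frac{\eps}{2}D^{-(k^2+1)}$, and put $T=2Hj$. The words of length at least $T$ contribute at most $2^{1-j}$ to $Z$. So the contribution $Z_{<T}$ of the shorter words satisfies $(1-\eps/2)Z\le Z_{<T}\le Z$.

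Pad the shorter words to length $T$ with a fresh letter $\$$. Add a new state that is entered on $\$$ with the stopping probability and has a $\$$-loop of weight $1$. Let the final vector be the indicator of this state. We obtain two non-negative word automata of length $T$. They give the values $P(w)$ and $Q(w)$ to the padded copy of $w$, and $0$ to all other inputs. Apply Theorem~\ref{th:common} with error $\eps/2$ to approximate $Z_{<T}$. For acyclic chains we have $H\le k$.
\end{proof}

\subsection{Graphical models with hidden variables}

A \emph{graphical model} has finitely many variables with values in $\Sigma$ and a list of non-negative rational tables, each depending on some of the variables. The product of the tables is assumed not to vanish identically, and is normalized to a distribution. The \emph{graph} of the model joins two variables if they occur in a common table. We compare the marginals $P,Q$ of two models on a common set $X$ of observed variables. Their hidden variables are disjoint.

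\begin{thm}\label{th:graphical}
The following can be approximated within relative error $\eps$, with probability at least $1-\delta$, in time polynomial in the input size, $|\Sigma|^{b+1}$, $1/\eps$ and $\log(1/\delta)$:
\begin{enumerate}
\item $d(P,Q)$ and $1-d(P,Q)$, given a tree decomposition of width $b$ of the union of the two graphs;
\item $d(P,Q)$, given a path decomposition of one graph and a tree decomposition of the other, both of width at most $b$.
\end{enumerate}
\end{thm}

\begin{proof}
We turn a model with a decomposition into a non-negative automaton by the usual message passing. Root the decomposition. Duplicate bags and add leaves until every bag has two children and every observed variable labels one leaf, whose parent bag contains it. The other new leaves are blank. Assign each table to one bag that contains its variables.

The vector of a bag is indexed by the assignments $\xi$ to its variables. Its entry at $\xi$ is the product of the tables assigned to the bag and of one factor per child. For a child bag, the factor is the sum of its entries that agree with $\xi$ on the shared variables. For the leaf of a variable $i$, it is the entry at $\xi(i)$. For a blank leaf, it is $1$. This rule is bilinear in the two children, and the width is at most $|\Sigma|^{b+1}$. The sum of the entries at the root is the unnormalized marginal. The normalizing constant is obtained by placing all-ones vectors at the leaves, and we divide the final vector by it.

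In case (1) we do this for both models over the same tree. The hidden variables of one model multiply the unnormalized marginal of the other by a constant, which normalization removes. Then Theorem~\ref{th:common} applies. In case (2), the construction for the path decomposition can be carried out on a comb, and so it yields a word automaton. Then Theorem~\ref{th:orders} applies.
\end{proof}

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|}
\hline
Representation of $P$ and $Q$ & $d(P,Q)$ & $1-d(P,Q)$\\
\hline
Common order or tree & \multicolumn{2}{c|}{FPRAS (Theorem~\ref{th:common})}\\
\hline
Finite words of unbounded length & \multicolumn{2}{c|}{polynomial in $H$ (Theorem~\ref{th:lmc})}\\
\hline
Two orders, or an order and a tree & FPRAS (Theorem~\ref{th:orders}) & NP-hard\\
\cline{1-2}
Two trees & quasi-polynomial (Corollary~\ref{c:trees}) & (Proposition~\ref{p:hard})\\
\hline
\end{tabular}
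\caption{Randomized approximation with relative error. In every row the number of hidden states is part of the input.}
\label{tab}
\end{table}

\begin{rem}[Contrast with exact computation]
For acyclic chains, approximating the distance is \#P-hard when the error is given in binary~\cite{Kie18}. So the polynomial dependence on $1/\eps$ cannot be replaced by a polynomial dependence on $\log(1/\eps)$, unless \#P has randomized polynomial-time algorithms.
\end{rem}

\section{Discussion}\label{s:discussion}

We consider two ways in which one might hope to strengthen the results.

\subsection{Other sums}

An FPRAS decides whether the answer is zero. The next proposition therefore rules out an FPRAS for two neighboring questions, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. Both reductions are standard, and the second goes back to~\cite{FHS78}.

\begin{prop}\label{p:hard}
It is NP-hard to decide whether the following sums are positive:
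\begin{enumerate}
\item $\sum_w\max(f(w),0)$, for a word automaton $f$;
\item $\sum_w\min(P(w),Q(w))$, for HMMs $P,Q$ with different orders.
\end{enumerate}
\end{prop}

\begin{proof}
Take a 3-CNF formula. For (1), let $f(w)$ be $1/2$ minus the number of clauses violated by the assignment $w$. This is a linear combination of products, so it has a small word automaton. It is positive exactly on satisfying assignments.

For (2), take one Boolean position for each occurrence of a variable. Let $P$ be uniform on the inputs in which all occurrences of each variable agree. Let $Q$ be uniform on the inputs that satisfy every clause. These are HMMs of constant width when the positions are grouped by variable and by clause, respectively. Their supports meet if and only if the formula is satisfiable.
\end{proof}

\subsection{The role of randomness}

The algorithms of~\cite{FLL24,Fu26} are deterministic. With an unbounded number of components, a deterministic scheme would have a further consequence.

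\begin{prop}
Suppose that the distance between a mixture of product distributions and a product distribution has a deterministic fully polynomial approximation scheme. Then the fraction of assignments satisfying a DNF formula can be approximated within additive error $\eps$, deterministically, in time polynomial in the size of the formula and $1/\eps$.
\end{prop}

\begin{proof}
Let the formula have $n$ variables and $r\ge1$ terms, each of them satisfiable. Let $c(w)$ be the number of terms satisfied by $w$, and let $\bar c$ be its average, which is easy to compute. Let $p_0$ be the fraction of assignments with $c(w)=0$. On $\{0,1\}^n\times\{0,1\}$ define
\begin{align*}
 P(w,0)&=2^{-n}\,c(w)/r, & P(w,1)&=2^{-n}(1-\bar c/r),\\
 Q(w,0)&=2^{-n}/(2r), & Q(w,1)&=2^{-n}(1-1/(2r)).
\end{align*}
Then $P$ is a mixture of $r+1$ product distributions, and $Q$ is a product distribution. The number $|c(w)-\frac12|$ equals $c(w)-\frac12$ when $c(w)\geq1$, and exceeds it by $1$ when $c(w)=0$. Hence
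\[
 2r\cdot d(P,Q)=p_0+(\bar c-\tfrac12)+|\bar c-\tfrac12|.
\]
Since $d(P,Q)\le1$, relative error $\eps/(2r)$ in the distance gives additive error $\eps$ in $p_0$.
\end{proof}

We know of no such algorithm for DNF formulas; see~\cite{GMR13} for a slightly super-polynomial one.

\section{Conclusions}

We have shown that hidden states do not obstruct relative approximation of the total variation distance over a finite horizon. The running time is polynomial in their number, and two hidden Markov models need not even use the same order of positions. Over a common order or tree, the same algorithm approximates the overlap and the size of the support.

Two questions remain. For automata over two different trees our bound is only quasi-polynomial, and we do not know whether there is an FPRAS. We also do not know whether there is one for two probabilistic context-free grammars restricted to words of a given length, where the tree itself is hidden.

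\end{document}
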